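# Sharp Strichartz inequalities on the line for non-even exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp constant and all maximizers in the Strichartz inequality for the one-dimensional Schrödinger equation, for every admissible pair $(q,r)$ with $4\le r\le 6$. The maximizers are exactly the Gaussians. This was known only for $r=4$ and $r=6$. The proof extends the Strichartz integrand from the light cone of $\mathbb R^{2,1}$ to the interior of the cone. There it satisfies a wave inequality whose two coefficients are affine in $r$.

## 1. Introduction

Let $2/q+d/r=d/2$, with $q,r\ge2$ and $(d,q,r)\ne(2,2,\infty)$. The Strichartz inequality states that
$$
\|e^{it\Delta}f\|_{L^q_tL^r_x(\mathbb R\times\mathbb R^d)}\le C\|f\|_{L^2(\mathbb R^d)}.
$$
Hundertmark and Zharnitsky [HZ] conjectured that Gaussians are the maximizers when $q=r$. Gonçalves [Go, Conjecture 1] stated the conjecture for all admissible pairs.

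### Previous results

For $2<r<\infty$ the sharp constant was known in three cases:

- $(d,q,r)=(1,6,6)$ and $(2,4,4)$, by Foschi [Fo] and Hundertmark–Zharnitsky [HZ];
- $(d,q,r)=(1,8,4)$, by Bennett–Bez–Carbery–Hundertmark [BBCH] and Carneiro [Ca].

In each case $r$ is an even integer dividing $q$. The $q$-th power of the norm is then a quadratic form in a tensor power of $f$, and the proofs depend on this.

For other exponents, maximizers exist away from the endpoints [Sh], and Gaussians are critical points [CQ]. Gonçalves, Negro and Oliveira e Silva [GNO] recently disproved the mixed-norm conjecture in certain ranges. For $d=1$, Gaussians are not even local maximizers when $r>10$. So the answer depends on the exponent.

Other recent work includes a sharpened $(1,8,4)$ inequality for even data [Su] and a numerical study [VFM]. For the sphere $\mathbb S^2$, Tang and Xu [TX] treated all exponents above the Stein–Tomas endpoint. To my knowledge, no sharp constant was known in the Schrödinger inequality above for any finite $r$ that is not an even integer, in any dimension.

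### The new result

A *Gaussian* is a function $\exp(-Ax^2+Bx+C)$ with $A,B,C\in\mathbb C$ and $\operatorname{Re}A>0$.

**Theorem 1.** *Let $4\le r\le6$ and $q=4r/(r-2)$. For every $f\in L^2(\mathbb R)$,*
$$
\|e^{it\partial_x^2}f\|_{L^q_tL^r_x(\mathbb R\times\mathbb R)}\le 2^{\frac1r-\frac14}\,r^{-\frac1{2r}}\,\|f\|_{L^2(\mathbb R)}.
$$
*A nonzero $f$ gives equality if and only if it is a Gaussian.*

This settles the conjecture on the whole segment joining the two known one-dimensional cases. It does not follow by interpolating between them, because the logarithm of the constant is strictly convex in $1/r$. The ranges $2<r<4$ and $6<r\le10$, and higher dimensions, are not settled here.

Theorem 2 in §6 gives a related family of sharp inequalities, which connects Theorem 1 to Lieb's inequality for the ambiguity function.

### The method

The argument has a parallel in Howe and Tan's study of homogeneous functions on light cones [HT]. They treat the degree of homogeneity as a continuous parameter and compute the infinitesimal action explicitly. Its coefficients are affine in the degree, and positivity is read off from the *barriers* at which they vanish. This detects positivity at non-integer degrees, where there is no polynomial model.

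The Strichartz problem has this form. Symmetric $2\times2$ matrices, with the determinant as quadratic form, are a copy of $\mathbb R^{2,1}$. The forward light cone consists of the matrices $vv^T$. Let $\rho_v$ be the probability density of the observable $v_1x-iv_2\partial_x$ in the state $f$. Then
$$
vv^T\longmapsto\Big(\int\rho_v^{r/2}\Big)^{q/r}
$$
is homogeneous of degree $-1$ on the cone. Up to a constant, the Strichartz integral is the invariant functional of [HT, §6.1] applied to it.

We extend this function to the interior and apply an invariant second-order operator. The result is a sum of two nonnegative terms, with coefficients $(r-4)/4$ and $(6-r)/4$. The two known cases are therefore the two barriers, and positivity holds between them. A mean value formula turns this positivity into Theorem 1.

Several ideas are borrowed:

- Heat flow was applied to Strichartz norms with even exponents in [BBCH], although to a different object.
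- Heat-flow identities that are polynomial in a real exponent appear in [BCT].
- Lemma 2 is the Robertson–Schrödinger uncertainty relation.
- Lemma 5 is a relative of Ásgeirsson's mean value theorem, proved by Riemann's method.

## 2. Phase space

Throughout, $\|f\|_2=1$ and
$$
m=\frac r2\in[2,3],\qquad s=\frac{m-1}2\in\Big[\frac12,1\Big],\qquad\text{so that}\quad \frac qr=\frac1s .
$$
Write $w=(x,\xi)\in\mathbb R^2$. The Wigner function
$$
W_f(x,\xi)=\frac1{2\pi}\int f\big(x+\tfrac y2\big)\overline{f\big(x-\tfrac y2\big)}e^{-i\xi y}\,dy
$$
is a nonzero real element of $L^2(\mathbb R^2)$. Put $f_\theta=e^{-i\theta(x^2-\partial_x^2)/2}f$. We use three standard facts. See [Fl, Chapters 1 and 4] for the first two and [Ta] for the third.

**(F1)** For $A\in SL_2(\mathbb R)$ there is a unitary operator $U_A$ with $W_f\circ A=W_{U_Af}$. Both $U_A$ and its inverse preserve the set of Gaussians. For the rotation $O_\theta$ through the angle $\theta$, we have $W_f\circ O_\theta=W_{f_\theta}$.

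**(F2)** If $g\in L^2(\mathbb R)$ is even and has norm one, then
$$
(W_f*W_g)(x,\xi)=\frac1{2\pi}\Big|\int f(y)\overline{g(y-x)}e^{-i\xi y}\,dy\Big|^2,
$$
and this is a bounded probability density.

**(F3)** For $|\theta|<\pi/2$ and $t=\frac12\tan\theta$, we have $|e^{it\partial_x^2}f(x)|=(\cos\theta)^{1/2}|f_\theta(x\cos\theta)|$.

Since $q(\frac12-\frac1r)=2$, (F3) gives
$$
\int_{\mathbb R}\|e^{it\partial_x^2}f\|_r^q\,dt=\frac12\int_{-\pi/2}^{\pi/2}\|f_\theta\|_r^q\,d\theta. \tag{1}
$$

### Extension to the interior of the cone

Let $\mathcal P$ be the cone of positive definite symmetric $2\times2$ matrices. For $S\in\mathcal P$ define
$$
\gamma_S(w)=\frac{e^{-S^{-1}w\cdot w}}{\pi\sqrt{\det S}},\qquad Q_S=W_f*\gamma_S,
$$
$$
M(S)=\int_{\mathbb R^2}|Q_S|^m\,dw,\qquad N(S)=M(S)^{1/s}.
$$
We add a superscript $f$ when needed. We have $\gamma_S*\gamma_T=\gamma_{S+T}$ and
$$
\Big(\int\gamma_S^m\Big)^{1/s}=\frac{c_0}{\det S},\qquad c_0:=\pi^{-2}m^{-1/s}. \tag{2}
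$$
By (F1), for $A\in SL_2(\mathbb R)$,
$$
Q^f_{ASA^T}\circ A=Q^{U_Af}_S,\qquad N^f(ASA^T)=N^{U_Af}(S). \tag{3}
$$

The function $g_R(y)=(R/\pi)^{1/4}e^{-Ry^2/2}$ has Wigner function $\gamma_{Z_R}$, where
$$
Z_R=\operatorname{diag}(1/R,R).
$$
By (F2) and (3), $Q_Z$ is a bounded probability density whenever $\det Z=1$. For $Z=I$ and $z=x-i\xi$, (F2) reads
$$
Q_I(w)=|F(z)|^2e^{-|z|^2/2},\qquad F(z)=c\,e^{-z^2/4}\int f(y)e^{-y^2/2+yz}\,dy, \tag{4}
$$
with a constant $c>0$. The function $F$ is entire.

If $F$ is the exponential of a polynomial of degree at most two, then so is the Fourier transform of $f(y)e^{-y^2/2}$. In that case $f$ is a Gaussian.

### Differential operators and regularity

On functions of $S$ define
$$
\partial=\begin{pmatrix}\partial_{S_{11}}&\frac12\partial_{S_{12}}\\[2pt] \frac12\partial_{S_{12}}&\partial_{S_{22}}\end{pmatrix},\qquad
\Box=\partial_{S_{11}}\partial_{S_{22}}-\tfrac14\partial_{S_{12}}^2,\qquad E=\operatorname{tr}(S\partial).
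$$
Thus $\Box$ is the wave operator and $E$ is the Euler operator. The chain rule gives
$$
\Box\,\varphi(u)=\varphi'(u)\,\Box u+\varphi''(u)\det(\partial u). \tag{5}
$$
The symbols $\nabla$ and $D^2$ refer to $w$. The Fourier transform of $\gamma_S$ is $e^{-S\eta\cdot\eta/4}$, so
$$
\partial Q_S=\tfrac14D^2Q_S,\qquad \Box Q_S=0. \tag{6}
$$

**Lemma 1.**

(a) *$M$ and $N$ are positive and $C^2$ on $\mathcal P$, and $M$ may be differentiated twice under the integral sign.*

(b) *If $\det S>1$, then $Q_S$ is a smooth, strictly positive probability density. The product of $Q_S^m$ with any polynomial in the $w$-derivatives of $\log Q_S$ is integrable.*

*Proof.* (a) The map $S\mapsto\gamma_S$ is smooth into $L^1\cap L^2$. Hence $S\mapsto Q_S$ is smooth into $L^2\cap L^\infty\subset L^m$. Since $m\ge2$, the functional $u\mapsto\int|u|^m$ is $C^2$ on real $L^m$. Finally $Q_S\ne0$, because the Fourier transform of $\gamma_S$ has no zeros.

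(b) Put $Z=S/\sqrt{\det S}$. Then $S-Z\in\mathcal P$ and $Q_S=Q_Z*\gamma_{S-Z}$, which proves the first assertion.

For each multi-index $\alpha$ and each $0<\delta<1$ we have $|\nabla^\alpha\gamma_{S-Z}|\le C\gamma_{S-Z}^{1-\delta}$. Jensen's inequality for the probability density $Q_Z$ gives $|\nabla^\alpha Q_S|\le CQ_S^{1-\delta}$. Every polynomial in the derivatives of $\log Q_S$ is therefore $O(Q_S^{-\delta})$ for every $\delta>0$. This suffices, since $Q_S\in L^1\cap L^\infty$ and $m>1$. ∎

Part (b) justifies the integrations by parts in §4. Each vector field used there is integrable and has integrable divergence.

## 3. A pointwise uncertainty inequality

**Lemma 2.** *Let $\kappa>0$ and let $\Phi$ be entire. Suppose that $|\Phi(z)|^2e^{-\kappa|z|^2}$ is a probability density on $\mathbb C=\mathbb R^2$ with finite moments of all orders. Let $\Sigma$ be its covariance matrix. Then $4\kappa\Sigma-I$ is positive definite and has determinant at least $1$. If the determinant equals $1$, then $\Phi$ is the exponential of a polynomial of degree at most two.*

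*Proof.* After a dilation we may assume $\kappa=1$. A translate of the density has the same form, with $\Phi$ translated and multiplied by the exponential of an affine function. So we may also assume that the mean is zero.

Use the norm and inner product of $L^2(\mathbb C,e^{-|z|^2})$, and put
$$
a=\|z\Phi\|^2,\qquad b=\langle z^2\Phi,\Phi\rangle .
$$
These are the expectations of $|z|^2$ and $z^2$. Hence $\Sigma$ has eigenvalues $(a\pm|b|)/2$.

Expanding $\Phi$ in the orthogonal monomials gives $\|\Phi'\|^2=a-1$ and $b=\langle z\Phi,\Phi'\rangle$. Therefore $a\ge1$, and $|b|^2\le a(a-1)$ by Cauchy–Schwarz.

The eigenvalues of $4\Sigma-I$ are $2a-1\pm2|b|$. Their sum is positive, and their product is
$$
1+4\big(a(a-1)-|b|^2\big)\ge1.
$$
Equality forces $\Phi'$ to be a constant multiple of $z\Phi$, which gives the last assertion. ∎

For $S\in\mathcal P$ with $\det S>1$, define
$$
\tau=\det S-1,\qquad K(S,w)=-\tfrac12D^2\log Q_S(w),\qquad Y(S,w)=\operatorname{adj}S-\tau K(S,w).
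$$
Here $\operatorname{adj}$ denotes the adjugate matrix. For any symmetric $2\times2$ matrix $K$,
$$
\det(\operatorname{adj}S-\tau K)-1=\tau\big(1-\operatorname{tr}(SK)+\tau\det K\big). \tag{7}
$$

**Lemma 3.** *The matrix $Y(S,w)$ is positive definite and $\det Y(S,w)\ge1$. If $f$ is not a Gaussian, then $\det Y(S,w)>1$ at every point.*

*Proof.* By (3), $Y^{U_Af}(S,w)=A^TY^f(ASA^T,Aw)A$. We may therefore assume $S=RI$ with $R>1$. Then
$$
Q_S(w)=\frac{e^{-|w|^2/(R-1)}}{\pi(R-1)}\int Q_I(v)\,e^{(2v\cdot w-|v|^2)/(R-1)}\,dv. \tag{8}
$$
Fix $w$, and normalize the integrand to a probability density in $v$. It has Gaussian decay, since $Q_I$ is bounded. By (4) it has the form required in Lemma 2, with
$$
\kappa=\frac12+\frac1{R-1}=\frac{R+1}{2(R-1)}.
$$
Here $\Phi$ is $F$ times the exponential of an affine function.

Let $\Sigma$ be the covariance of this density. Differentiating the logarithm of (8) twice gives
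$$
K=\frac{I}{R-1}-\frac{2\Sigma}{(R-1)^2}.
$$
Hence $Y=RI-(R^2-1)K=4\kappa\Sigma-I$. Now apply Lemma 2 and the remark after (4). ∎

## 4. The two barriers

Define
$$
L=(\det S-1)\,\Box+\tfrac12(E+1).
$$
For fixed $S$ with $\det S>1$, let $\langle\,\cdot\,\rangle$ denote the average with respect to the probability measure $Q_S^m\,dw/M(S)$.

**Proposition 4.** *For $\det S>1$,*
$$
\frac{\tau\,LN}{N}=\Big(s-\frac12\Big)\big(\langle\det Y\rangle-1\big)+(1-s)\big(\det\langle Y\rangle-1\big). \tag{9}
$$
*Consequently $LN\ge0$ on $\{\det S>1\}$. If $f$ is not a Gaussian, then $LN>0$ everywhere on this set.*

*Proof.* Write $Q=Q_S$ and $\ell=\log Q$. Then $D^2Q=Q\,(D^2\ell+\nabla\ell\otimes\nabla\ell)$ and $D^2\ell=-2K$.

*First derivatives.* Integration by parts gives
$$
m\int Q^m\,\nabla\ell\otimes\nabla\ell=-\int Q^mD^2\ell .
$$
By (6),
$$
\partial M=\frac m4\int Q^{m-1}D^2Q=\frac{m-1}4\int Q^mD^2\ell=-sM\langle K\rangle. \tag{10}
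$$

*The wave operator.* Put $B=\operatorname{adj}(D^2\ell)$. By (5) and (6),
$$
\Box M=\frac{m(m-1)}{16}\int Q^{m-2}\det D^2Q
=\frac{m(m-1)}{16}\int Q^m\big(\det D^2\ell+B\nabla\ell\cdot\nabla\ell\big).
$$
The rows of the symmetric matrix $B$ are divergence free. Hence
$$
\operatorname{div}(Q^mB\nabla\ell)=Q^m\big(m\,B\nabla\ell\cdot\nabla\ell+2\det D^2\ell\big).
$$
The left side has integral zero. It follows that
$$
\Box M=\frac{(m-1)(m-2)}{16}\int Q^m\det D^2\ell=s\Big(s-\frac12\Big)M\langle\det K\rangle. \tag{11}
$$

*Passing to $N=M^{1/s}$.* Equations (5), (10) and (11) give
$$
\frac{EN}N=-\operatorname{tr}(S\langle K\rangle),\qquad
\frac{\Box N}N=\Big(s-\frac12\Big)\langle\det K\rangle+(1-s)\det\langle K\rangle .
$$
The two coefficients add up to $\frac12$. Therefore
$$
\frac{LN}N=\Big(s-\frac12\Big)\big\langle1-\operatorname{tr}(SK)+\tau\det K\big\rangle
+(1-s)\big(1-\operatorname{tr}(S\langle K\rangle)+\tau\det\langle K\rangle\big).
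$$
Applying (7) to $K$ and to $\langle K\rangle$ proves (9).

*Signs.* Lemma 3 gives $\langle\det Y\rangle\ge1$. By Minkowski's determinant inequality, $\sqrt{\det}$ is concave on $\mathcal P$. Hence
$$
\sqrt{\det\langle Y\rangle}\ge\big\langle\sqrt{\det Y}\big\rangle\ge1 .
$$
If $f$ is not a Gaussian, then both $\langle\det Y\rangle$ and $\det\langle Y\rangle$ exceed $1$. The coefficients in (9) are
$$
s-\frac12=\frac{r-4}4,\qquad 1-s=\frac{6-r}4 .
$$
They are nonnegative and not both zero. ∎

## 5. A mean value formula

For $\lambda,\mu>0$ put
$$
n(\lambda,\mu)=\frac1\pi\int_{-\pi/2}^{\pi/2}N\big(O_\theta\operatorname{diag}(\mu,\lambda)O_\theta^T\big)\,d\theta .
$$
This is the rotational average of $N$, written as a function of the eigenvalues. By Lemma 1(a) it is $C^2$ on $(0,\infty)^2$, including the curve $\lambda\mu=1$.

Use the coordinates $y_0=(S_{11}+S_{22})/2$, $y_1=(S_{11}-S_{22})/2$, $y_2=S_{12}$. Then $\Box=\frac14(\partial_{y_0}^2-\partial_{y_1}^2-\partial_{y_2}^2)$, and the eigenvalues of $S$ are $y_0\pm(y_1^2+y_2^2)^{1/2}$. So $L$ commutes with rotations. On rotation-invariant functions, for $\lambda>\mu$,
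$$
\Box=\partial_\lambda\partial_\mu-\frac{\partial_\lambda-\partial_\mu}{2(\lambda-\mu)},\qquad E=\lambda\partial_\lambda+\mu\partial_\mu .
$$
Put $\omega=(\lambda\mu-1)(\lambda-\mu)$ and $\mathcal L=(\lambda-\mu)L$. With subscripts denoting derivatives,
$$
\mathcal Ln=\omega\,n_{\lambda\mu}+\tfrac12\omega_\mu n_\lambda+\tfrac12\omega_\lambda n_\mu+\tfrac12(\lambda-\mu)n. \tag{12}
$$
By Proposition 4, $\mathcal Ln\ge0$ for $1/\lambda<\mu<\lambda$. The inequality is strict if $f$ is not a Gaussian.

**Lemma 5.** *Let $R>1$ and $P(y)=(R-y)(y-1/R)$. Then*
$$
R\,n(R,R)-n(R,1/R)=\int_1^R\!\!\int_{1/\lambda}^{\lambda}\frac{\mathcal Ln(\lambda,\mu)}{\sqrt{P(\lambda)P(\mu)}}\,d\mu\,d\lambda. \tag{13}
$$

*Proof.* Let $G(\lambda,\mu)=(P(\lambda)P(\mu))^{-1/2}$ on $(1/R,R)^2$.

*Step 1: $\mathcal LG=0$.* Put
$$
a_1=\frac1{\lambda-R},\quad b_1=\frac1{\lambda-1/R},\quad a_2=\frac1{\mu-R},\quad b_2=\frac1{\mu-1/R}.
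$$
Then $G_\lambda=-\frac12(a_1+b_1)G$ and $G_\mu=-\frac12(a_2+b_2)G$. Also $a_1-a_2=-(\lambda-\mu)a_1a_2$, and likewise for $b_1-b_2$. Hence
$$
\frac{4\Box G}G=a_1b_2+b_1a_2,\qquad
\frac{2(E+1)G}G=(1-\lambda a_1-\mu b_2)+(1-\lambda b_1-\mu a_2).
$$
Clearing denominators shows that
$$
1-\lambda a_1-\mu b_2=(1-\lambda\mu)a_1b_2,\qquad 1-\lambda b_1-\mu a_2=(1-\lambda\mu)b_1a_2 .
$$
Thus $LG=0$.

*Step 2: a monotone quantity.* Put $J=\omega G_\mu+\frac12\omega_\mu G$. Expanding the derivatives and using (12) gives
$$
G\,\mathcal Ln-n\,\mathcal LG=\partial_\mu\Big[G\big(\omega n_\lambda+\tfrac12\omega_\lambda n\big)\Big]-\partial_\lambda(Jn). \tag{14}
$$
For $1\le\lambda<R$ define
$$
\Lambda(\lambda)=\int_{1/\lambda}^\lambda J(\lambda,\mu)\,n(\lambda,\mu)\,d\mu .
$$
Then $\Lambda(1)=0$.

Let $\mu(\lambda)$ be either endpoint of integration. Since $\omega(\lambda,\mu(\lambda))=0$, we have $\omega_\mu\mu'=-\omega_\lambda$ there. The endpoint terms in $\Lambda'$ are therefore
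$$
\big[Jn\,\mu'\big]_{1/\lambda}^{\lambda}=-\big[\tfrac12\omega_\lambda Gn\big]_{1/\lambda}^{\lambda}.
$$
By (14) and Step 1,
$$
\int_{1/\lambda}^\lambda\partial_\lambda(Jn)\,d\mu=\big[\tfrac12\omega_\lambda Gn\big]_{1/\lambda}^{\lambda}-\int_{1/\lambda}^\lambda G\,\mathcal Ln\,d\mu .
$$
The brackets cancel, and we obtain
$$
\Lambda'(\lambda)=-\int_{1/\lambda}^\lambda G\,\mathcal Ln\,d\mu. \tag{15}
$$

*Step 3: the limit $\lambda\uparrow R$.* We have $\omega=\lambda P(\mu)-\mu P(\lambda)$ and $\mu P'(\mu)-P(\mu)=1-\mu^2$. It follows that
$$
J=\frac{\omega_\mu P(\mu)-\omega P'(\mu)}{2P(\lambda)^{1/2}P(\mu)^{3/2}}=\frac{\sqrt{P(\lambda)}}2\cdot\frac{1-\mu^2}{P(\mu)^{3/2}} .
$$
As $\lambda\uparrow R$, this tends to zero uniformly for $\mu$ in compact subsets of $(1/R,R)$. It is positive for $\mu<1$ and negative for $\mu>1$.

Put $h=R-1/R=P'(1/R)=-P'(R)$. Since $P$ has simple zeros,
$$
\int_1^\lambda\frac{1-\mu^2}{P(\mu)^{3/2}}\,d\mu\sim\frac{2(1-R^2)}{h\sqrt{P(\lambda)}},\qquad
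\int_{1/\lambda}^1\frac{1-\mu^2}{P(\mu)^{3/2}}\,d\mu\sim\frac{2(1-R^{-2})}{h\sqrt{P(1/\lambda)}} .
$$
Moreover $P(1/\lambda)=P(\lambda)/\lambda^2$. Hence
$$
\int_1^\lambda J\,d\mu\to-R,\qquad \int_{1/\lambda}^1J\,d\mu\to1,
$$
and these masses concentrate at $\mu=R$ and $\mu=1/R$ respectively. By continuity of $n$,
$$
\Lambda(\lambda)\to n(R,1/R)-R\,n(R,R).
$$
Integrating (15) and using monotone convergence proves (13). ∎

Define
$$
\mathcal D_R(f)=\int_1^R\!\!\int_{1/\lambda}^\lambda\frac{\mathcal Ln(\lambda,\mu)}{\sqrt{\lambda\mu}}\,d\mu\,d\lambda,\qquad \mathcal D(f)=\sup_{R>1}\mathcal D_R(f).
$$
The quantity $\mathcal D_R(f)$ is nonnegative and nondecreasing in $R$. It is strictly positive if $f$ is not a Gaussian.

On $(1/R,R)$ we have $P(y)\le Ry$. Also $n(R,R)=N(RI)$. Multiplying (13) by $R$ therefore gives
$$
R\,n(R,1/R)+\mathcal D_R(f)\le R^2N(RI). \tag{16}
$$

## 6. Proof of Theorem 1

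We let $R\to\infty$ in (16).

**The right side.** We have $Q_{RI}=Q_I*\gamma_{(R-1)I}$, and $Q_I$ is a probability density. By Young's inequality and (2),
$$
N(RI)\le\frac{c_0}{(R-1)^2}. \tag{17}
$$

**The left side.** By (F1) and (3),
$$
n(R,1/R)=\frac1\pi\int_{-\pi/2}^{\pi/2}N^{f_\theta}(Z_R)\,d\theta. \tag{18}
$$
Let $\psi\in L^2(\mathbb R)$ have norm one. By (F2) with $g=g_R$,
$$
\sqrt R\;Q^\psi_{Z_R}(x,\sqrt R\,\eta)=\frac1{2\pi^{3/2}}\Big|\int\psi\Big(x+\frac y{\sqrt R}\Big)e^{-y^2/2-i\eta y}\,dy\Big|^2 .
$$
At every Lebesgue point $x$ of $\psi$, and for every $\eta$, this tends to $\pi^{-1/2}e^{-\eta^2}|\psi(x)|^2$. Furthermore,
$$
R^sM^\psi(Z_R)=\iint\big(\sqrt R\;Q^\psi_{Z_R}(x,\sqrt R\,\eta)\big)^m\,dx\,d\eta .
$$
Fatou's lemma gives
$$
\liminf_{R\to\infty}R^sM^\psi(Z_R)\ge\pi^{-s}m^{-1/2}\|\psi\|_r^r .
$$
Raise this to the power $1/s$, take $\psi=f_\theta$, and apply Fatou's lemma in (18). We obtain
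$$
\liminf_{R\to\infty}R\,n(R,1/R)\ge\pi^{-2}m^{-1/(2s)}\int_{-\pi/2}^{\pi/2}\|f_\theta\|_r^q\,d\theta. \tag{19}
$$

**Conclusion.** Combining (1), (16), (17) and (19) gives
$$
\int_{\mathbb R}\|e^{it\partial_x^2}f\|_r^q\,dt\le\frac12\Big(\frac r2\Big)^{-\frac q{2r}}\Big(1-\frac{\mathcal D(f)}{c_0}\Big). \tag{20}
$$
Since $\frac1q=\frac14-\frac1{2r}$, we have $2^{-1/q}(r/2)^{-1/(2r)}=2^{1/r-1/4}r^{-1/(2r)}$. This proves the inequality of Theorem 1. If $f$ is not a Gaussian, then $\mathcal D(f)>0$ and the inequality is strict.

For $f=g_1$ we have $f_\theta=e^{-i\theta/2}g_1$ and $\|g_1\|_r^q=\pi^{-1}(r/2)^{-q/(2r)}$. By (1), equality holds. Every Gaussian is obtained from $g_1$ by dilation, translation, modulation, multiplication by a constant and the Schrödinger flow. These operations preserve the Strichartz quotient, so every Gaussian gives equality. ∎

### The inequality at finite $R$

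The same argument gives a sharp inequality before passing to the limit.

**Theorem 2.** *Let $4\le r\le6$, $q=4r/(r-2)$, $R\ge1$ and $\|f\|_2=1$. Put*
$$
V_R\psi(x,\xi)=(2\pi)^{-1/2}\int\psi(y)\,g_R(y-x)\,e^{-i\xi y}\,dy .
$$
*Then*
$$
\frac1\pi\int_{-\pi/2}^{\pi/2}\|V_Rf_\theta\|_{L^r(\mathbb R^2)}^q\,d\theta\le\frac1{\pi^2}\Big(\frac r2\Big)^{-q/r}\frac R{(R+1)^2},
$$
*with equality for $f=g_1$.*

*Proof.* By (F2) and (18), the left side is $n(R,1/R)$. It is at most $R\,N(RI)$, by (16) if $R>1$ and trivially if $R=1$.

At $S=RI$ with $R>1$, Lemma 3 gives $\operatorname{tr}Y\ge2$. Equivalently, $\operatorname{tr}K\le2/(R+1)$. By (10),
$$
\frac d{dR}\log N(RI)=-\operatorname{tr}\langle K\rangle\ge-\frac2{R+1}.
$$
So $(R+1)^2N(RI)$ is nondecreasing on $[1,\infty)$, and by (17) it is at most $c_0$. This proves the inequality. For $f=g_1$ we have $Q_S=\gamma_{S+I}$, and (2) gives equality. ∎

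At $R=1$, Theorem 2 is Lieb's inequality [Li] for a Gaussian window and these exponents. As $R\to\infty$ it yields the inequality of Theorem 1.

## References

[BBCH] J. Bennett, N. Bez, A. Carbery, D. Hundertmark, *Heat-flow monotonicity of Strichartz norms*, Anal. PDE 2 (2009), 147–158.

[BCT] J. Bennett, A. Carbery, T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006), 261–302.

[Ca] E. Carneiro, *A sharp inequality for the Strichartz norm*, Int. Math. Res. Not. (2009); arXiv:0809.4054.

[CQ] M. Christ, R. Quilodrán, *Gaussians rarely extremize adjoint Fourier restriction inequalities for paraboloids*, Proc. Amer. Math. Soc. 142 (2014); arXiv:1012.1346.

[Fl] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[Fo] D. Foschi, *Maximizers for the Strichartz inequality*, J. Eur. Math. Soc. 9 (2007), 739–774.

[Go] F. Gonçalves, *Orthogonal polynomials and sharp estimates for the Schrödinger equation*, Int. Math. Res. Not. (2019); arXiv:1702.08510.

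[GNO] F. Gonçalves, G. Negro, D. Oliveira e Silva, *Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schrödinger equation*, arXiv:2609.11644.

[HT] R. E. Howe, E.-C. Tan, *Homogeneous functions on light cones: the infinitesimal structure of some degenerate principal series representations*, Bull. Amer. Math. Soc. 28 (1993), 1–74.

[HZ] D. Hundertmark, V. Zharnitsky, *On sharp Strichartz inequalities in low dimensions*, Int. Math. Res. Not. (2006), Art. ID 34080.

[Li] E. H. Lieb, *Integral bounds for radar ambiguity functions and Wigner distributions*, J. Math. Phys. 31 (1990), 594–599.

[Sh] S. Shao, *Maximizers for the Strichartz and the Sobolev–Strichartz inequalities for the Schrödinger equation*, Electron. J. Differential Equations (2009), No. 3.

[Su] S. Suzuki, *A sharpened $L^8_tL^4_x$-Strichartz estimate for even initial data*, arXiv:2610.31543.

[Ta] T. Tao, *A pseudoconformal compactification of the nonlinear Schrödinger equation and applications*, New York J. Math. 15 (2009), 265–282.

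[TX] H. Tang, Z. Xu, *Sharp Fourier extension inequalities on $\mathbb S^2$ for all $q>4$*, arXiv:2611.20898.

[VFM] N. Valenzuela, R. Freire, C. Muñoz, *Neural discovery of Strichartz extremizers*, arXiv:2605.04918.
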